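\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{prob}{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\rank}{\operatorname{rank}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\s}{\mathcal S}
\newcommand{\Nb}{\mathcal N}
\newcommand{\G}{\Gamma}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Edmonds' problem for matrices of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

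\begin{abstract}
Edmonds' problem asks whether a space of square matrices, given by a spanning set, has a non-singular member. Deterministic polynomial time algorithms have long been known when the spanning matrices have rank one (linear matroid intersection), and when they are skew-symmetric of rank two (linear matroid parity).

In this paper, we solve the problem for arbitrary matrices of rank at most two. More precisely, we compute the rank of $W_0+x_1W_1+\cdots+x_nW_n$ in deterministic polynomial time, in any characteristic, whenever $W_1,\ldots,W_n$ have rank at most two; the matrix $W_0$ is unrestricted. In particular, one can test in deterministic polynomial time whether a determinant in which every variable occurs at most twice vanishes identically. The algorithm is a local search that changes four variables at a time, and its correctness rests on a local-to-global theorem for such determinants.

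As an application, we solve the membership problem for orbit semigroups of quiver representations whose path maps have rank at most two. No tameness or saturation hypothesis is needed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $K$ be a field, let $W_0,\ldots,W_n\in K^{N\times N}$, and put
$$
W(x)=W_0+x_1W_1+\cdots+x_nW_n .
$$
The \emph{generic rank} of $W$ is its rank over the field $K(x_1,\ldots,x_n)$. Edmonds \cite{Edm67} asked for an efficient way to compute it. Random substitution works, but a deterministic polynomial time algorithm for all inputs would imply circuit lower bounds that are at present out of reach \cite{KI04}. One therefore looks for large classes of inputs that can be handled.

Most known classes share one feature: the generic rank agrees with the non-commutative rank, so that singularity is always explained by a subspace that the matrices map into a smaller one. This is the Edmonds--Rado property of Gurvits \cite{Gur04}. It holds for spaces spanned by matrices of rank one \cite{Lov89, IKS10}, for triangularizable spaces \cite{IKQS15}, and for generic partitioned matrices with $2\times2$ blocks \cite{HI20}. Chindris and Kline \cite{CK20} identified it with the saturation of a weight in the orbit semigroup of a quiver representation, and obtained further classes from tame algebras. The non-commutative rank can be computed in polynomial time \cite{GGOW20, IQS18}, and even in $\mathsf{NC}$ \cite{CGGRT26}. So the difficulty of Edmonds' problem lies entirely with the classes in which saturation fails.

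Saturation fails as soon as matrices of rank two are allowed, as the $3\times 3$ skew-symmetric matrices show. The principal positive result here is due to Lov\'asz \cite{Lov89}: for \emph{skew-symmetric} matrices of rank two, Edmonds' problem is the linear matroid parity problem, which contains matching in general graphs and is solvable in polynomial time. Geelen and Iwata \cite{GI05} treated mixed skew-symmetric matrices by an algebraic method. A different rank two problem, that of deciding whether two matrices have the same principal minors, was solved by Chatterjee, Ghosh, Gurjar, and Raj \cite{CGGR25}. For recent work on blow-ups of matrices with coefficients of low rank, see \cite{Hir26, Iwa26}. To our knowledge, no deterministic polynomial time algorithm was known for the following problem.

\begin{prob}[\textbf{Edmonds' problem in rank two}]
Given $W_0,\ldots,W_n\in K^{N\times N}$ with $\rank W_i\leq 2$ for all $i\geq 1$, compute the generic rank of $W$.
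\end{prob}

\subsection{Main results and their quiver formulation}
Running times count arithmetic operations in $K$. If $K$ is infinite, we assume that polynomially many distinct elements of $K$ are available. Over $\QQ$ and over finite fields, the number of bit operations is polynomial as well.

\begin{theorem}[\textbf{Edmonds' problem in rank two}]\label{main-thm}
Assume that $\rank W_i\leq 2$ for all $1\leq i\leq n$. Then the generic rank of $W_0+x_1W_1+\cdots+x_nW_n$ can be computed in deterministic polynomial time. If $|K|\geq 3$, one can also find in deterministic polynomial time a point of $K^n$ at which this rank is attained.
\end{theorem}

To a point $x\in K^n$ and a largest non-singular submatrix of $W(x)$, we will attach an explicit list of $O((N+n)^2n^2)$ rational functions, called \emph{tests}. We call $x$ \emph{steady} if every test that vanishes at $x$ vanishes identically when any four coordinates of $x$ are allowed to vary (see Definition \ref{steady-defn}). A steady point is easily found by local search. The substance of the paper is the next result.

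\begin{theorem}[\textbf{Local-to-global principle}]\label{local-global-thm}
Assume that $\rank W_i\leq 2$ for all $1\leq i\leq n$. If $x\in K^n$ is steady, then $\rank W(x)$ equals the generic rank of $W$.
\end{theorem}

A variable that occurs in at most two entries of a matrix has a coefficient matrix of rank at most two. Theorem \ref{main-thm} thus has the following special case.

\begin{corollary}[\textbf{Read-twice determinants}]\label{read-twice-coro}
Let $M$ be a matrix whose entries are constants or variables, with each variable occurring at most twice. The rank of $M$ can be computed in deterministic polynomial time. If $|K|\geq 3$, so can a completion of $M$ over $K$ of maximum rank.
\end{corollary}

The restriction on $K$ cannot be removed unless $\mathsf{P}=\mathsf{NP}$, because over $\mathbb F_2$ this completion problem is $\mathsf{NP}$-hard \cite{HKY06}.

Now let $Q$ be an acyclic quiver, $W$ a complex representation of $Q$, and $\sigma\in\ZZ^{Q_0}$ a weight. The orbit semigroup $\s_Q(W)$ is the set of weights of those semi-invariants that do not vanish at $W$. The weight $\sigma$ is \emph{$W$-saturated} unless $\sigma\notin\s_Q(W)$ while a positive multiple of $\sigma$ lies in $\s_Q(W)$. The membership test of \cite{CK20} applies to saturated weights. The following one applies to all weights, and to wild quivers.

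\begin{corollary}[\textbf{Membership to orbit semigroups}]\label{quiver-coro}
Assume that $\rank W(p)\leq 2$ for every oriented path $p$ from a vertex where $\sigma$ is positive to a vertex where $\sigma$ is negative. Then one can decide whether $\sigma\in\s_Q(W)$, and whether $\sigma$ is $W$-saturated, in deterministic time polynomial in the sizes of $Q$ and $W$ and in $\sum_{v\in Q_0}|\sigma(v)|$.
\end{corollary}

The idea of improving a substitution by local changes, with a secondary objective to measure progress while the rank stays fixed, is due to Geelen \cite{Gee99, Gee00}; see also \cite{GI05}. Local search on the rank alone gives an approximation scheme for arbitrary inputs \cite{BJP18}. Our contribution is the choice of the secondary objective and the proof that it suffices in the absence of any given symmetry.

To prove Theorem \ref{local-global-thm}, we study a smallest counterexample. It yields a non-zero function that vanishes on every coordinate hyperplane, a situation also exploited by Shpilka and Volkovich \cite{SV15} for read-once formulas. We attach a graph to this counterexample and show that it is $3$-connected. We then show that certain scalars $m_{ik}$, which measure the failure of skew-symmetry, are all zero. This produces a hidden skew-symmetric structure, which forces the function to vanish.

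\section{Background on Schur complements and networks}\label{background-sec}

\subsection{Networks}
Throughout, $L$ is a field, $E$ is a finite set not containing $0$, and $\one$ is an identity matrix. For $S\subseteq E$, we write $\overline S=\{0\}\cup S$.

A \emph{network} on $E$ over $L$ is a square block matrix $\G$ whose block rows and block columns are indexed by $\overline E$, where the block $0$ has size one and all other blocks have size two. Subscripts denote submatrices, and $\bullet$ stands for all rows or all columns. We set
$$
F=\G_{00},\qquad b_i=\G_{i0},\qquad c_i=\G_{0i},\qquad a_{ik}=c_i\G_{ik}b_k\qquad(i,k\in E),
$$
and likewise $b_S=\G_{S0}$ and $c_S=\G_{0S}$. Thus $b_i$ is a column and $c_i$ is a row, both of length two. For $y=(y_i)_{i\in E}$, let $Y$ be the block diagonal matrix with $2\times 2$ blocks $y_i\one$, and define a new network by
\begin{equation}\label{flow-eqn}
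\G(y)=\G+\G_{\bullet E}\,Y(\one-\G_{EE}Y)^{-1}\,\G_{E\bullet}.
\end{equation}
Equivalently, $w=\G(y)z$ is the solution of $w=\G z+\G_{\bullet E}Yw_E$. It follows that
\begin{equation}\label{system-eqn}
b_E(y)=b_E+\G_{EE}Yb_E(y),\qquad F(y)=F+c_EYb_E(y),
\end{equation}
and that $\G(y)(y')=\G(y+y')$. We also have $\G^T(y)=\G(y)^T$. The derivative of $\G(y)$ with respect to $y_k$ at $y=0$ is
\begin{equation}\label{derivative-eqn}
\partial_k\G=\G_{\bullet k}\G_{k\bullet}.
\end{equation}
We use (\ref{derivative-eqn}) to regard $\partial_k$ as a derivation on polynomials in the entries of $\G$.

For $X\subseteq E$, let $\G^X$ denote $\G(y)$, where the $y_i$ with $i\in X$ are new indeterminates and the other $y_i$ are zero. This is a network on $E$ over $L(y_X)$. Its entries are regular at the origin, where they specialize to those of $\G$. A superscript $X$ on any quantity means that it is computed for $\G^X$.

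\begin{definition}
A subset $S\subseteq E$ is \emph{null} for $\G$ if $F^S=0$.
\end{definition}

Whether $S$ is null depends only on $\G_{\overline S\,\overline S}$, and subsets of null sets are null. We will constantly use the following consequence of the rule $\G(y)(y')=\G(y+y')$: for any $S,X\subseteq E$,
$$
S\text{ is null for }\G^X\iff S\cup X\text{ is null for }\G .
$$

Let $e_0$ be the unit column vector of the block $0$. Two networks $\G$ and $\G'$ are \emph{equivalent} if
$$
\G'=(\one+\pi e_0^T)\,\G\,(\one+e_0\rho^T)
$$
for column vectors $\pi,\rho$ such that both outer factors are invertible. In other words, we may rescale row $0$ and column $0$, and add multiples of them to the other rows and columns.

\begin{lemma}\label{equiv-lemma}
Equivalent networks have the same null sets.
\end{lemma}

\begin{proof}
We have
$$
F(y)\det(\one-\G_{EE}Y)=\det\begin{pmatrix}F&-c_EY\\ b_E&\one-\G_{EE}Y\end{pmatrix}.
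$$
An equivalence acts on the matrix on the right by row and column operations, which multiply its determinant by a non-zero constant.
\end{proof}

\begin{lemma}[\textbf{Gluing null sets}]\label{gluing-lemma}
Let $T\subseteq E$ be a non-empty set, partitioned into null sets. Assume that for any two distinct parts $C$ and $D$,
$$
c_Dz=0\ \Longrightarrow\ \G_{CD}\,z\in L\,b_C .
$$
Then $T$ is null.
\end{lemma}

\begin{proof}
We work with power series in $y_T$. For a part $C$, put $\beta_C=(\one-\G_{CC}Y_C)^{-1}b_C$. Since $C$ is null, $F=0$ and $c_CY_C\beta_C=0$. Applying the hypothesis to each coefficient of $Y_D\beta_D$, we get $\G_{CD}Y_D\beta_D=\varphi_{CD}\,b_C$ for $C\neq D$, where $\varphi_{CD}$ is a power series without constant term. The linear system
$$
\kappa_C=1+\sum_{D\neq C}\varphi_{CD}\,\kappa_D
$$
therefore has a solution in power series. The vector with components $\kappa_C\beta_C$ satisfies the first equation of (\ref{system-eqn}) on $T$, so it equals $b_T(y)$. The second equation now gives $F(y)=\sum_C\kappa_C\,c_CY_C\beta_C=0$.
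\end{proof}

\subsection{The networks of a linear matrix}\label{transfer-sec}
Assume that $\rank W_i\leq 2$ for all $i\in E=\{1,\ldots,n\}$. Fix factorizations $W_i=B_iC_i$ with $B_i\in K^{N\times2}$ and $C_i\in K^{2\times N}$. Let $B$ be the block row formed by the $B_i$, and let $C$ be the block column formed by the $C_i$. Then $W(x+y)=W(x)+BYC$.

Let $I,J$ be sets of rows and columns such that $W(x)_{IJ}$ is non-singular. Denote by $\Theta(x)$ the Schur complement of $W(x)_{IJ}$ in
$$
\begin{pmatrix}W(x)&B\\ C&0\end{pmatrix}.
$$
Its rows are indexed by the complement $I^c$ together with one block of size two for each $i\in E$. Its columns are indexed by $J^c$ together with the same blocks. We have
\begin{equation}\label{rank-eqn}
\rank W(x)=|I|+\rank\Theta(x)_{I^cJ^c}.
\end{equation}

The matrix $\Theta=\Theta(x)$ sends $(v_{J^c},z)$ to $\big((W(x)v+Bz)_{I^c},\,Cv\big)$, where $v_J$ is determined by the condition $(W(x)v+Bz)_I=0$. Replacing $x$ by $x+y$ has the same effect as replacing $z$ by $z+YCv$. Hence, as rational functions of $y$,
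\begin{equation}\label{theta-eqn}
\Theta(x+y)=\Theta+\Theta_{\bullet E}\,Y(\one-\Theta_{EE}Y)^{-1}\,\Theta_{E\bullet}.
\end{equation}

Let $\alpha$ be any single row and $\beta$ any single column of $\Theta$; they are allowed to lie in the blocks indexed by $E$. We obtain a network on $E$ by setting
$$
\Theta[\alpha,\beta]=\begin{pmatrix}\Theta_{\alpha\beta}&\Theta_{\alpha E}\\ \Theta_{E\beta}&\Theta_{EE}\end{pmatrix}.
$$
By (\ref{theta-eqn}), passing from $x$ to $x+y$ transforms this network according to (\ref{flow-eqn}).

\section{Steady points and the algorithm}\label{algorithm-sec}

For a row $c=(\gamma_1,\gamma_2)$, let $\bar c$ be the column $(\gamma_2,-\gamma_1)^T$. If $b\neq0$ is a column with $cb=0$, then $\bar c$ is a multiple of $b$.

\begin{definition}\label{steady-defn}
\begin{enumerate}
\item The \emph{tests} of a network on $E$ are the following polynomials in its entries:
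\begin{enumerate}[(a)]
\item $F$;
\item $a_{ik}$, for $i,k\in E$;
\item $g\,\partial_kf-f\,\partial_kg$, where $f=(b_i)_u(\bar c_k)_v$ and $g=(\bar c_i)_u(b_k)_v$, for $i,k\in E$ and $u,v\in\{1,2\}$.
\end{enumerate}
\item A network $\G$ is \emph{steady} if every test that vanishes at $\G$ also vanishes at $\G^X$, for all $X\subseteq E$ with $|X|\leq4$.
\item A point $x\in K^n$ is \emph{steady} if, for some non-singular submatrix $W(x)_{IJ}$ of size $\rank W(x)$, all the networks $\Theta(x)[\alpha,\beta]$ are steady.
\end{enumerate}
\end{definition}

We now deduce the algorithmic statements from Theorem \ref{local-global-thm}, which is proved in the next section.

\begin{proof}[Proof of Theorem \ref{main-thm}]
For fixed $I$ and $J$, the networks $\Theta(x)[\alpha,\beta]$ have altogether at most $\tau=(N+2n)^2(1+5n^2)$ tests. Each test is homogeneous of degree at most five in the entries of $\Theta(x)$. Each such entry is a polynomial in $x$ of degree at most $N$, divided by $\delta(x)=\det W(x)_{IJ}$. So each test is a polynomial in $x$ of degree at most $5N$, divided by a power of $\delta(x)$.

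Fix $\Sigma\subseteq K$ with $|\Sigma|=5N(\tau+1)+1$. If $K$ is too small for this, first pass to a finite extension of polynomial size, which can be found by exhaustive search and does not affect the generic rank. Call two points of $\Sigma^n$ neighbors if they differ in at most four coordinates. Start from any $x\in\Sigma^n$ and any largest non-singular submatrix $W(x)_{IJ}$, and perform the following moves for as long as possible.
\begin{enumerate}
\item If $W$ has larger rank at some neighbor, move there and choose a new largest non-singular submatrix.
\item Otherwise, if there is a neighbor at which $\delta\neq0$ and more tests are non-zero than at $x$, move there and keep $I$ and $J$.
\end{enumerate}
There are at most $(N+1)(\tau+1)$ moves. Each one requires linear algebra at no more than $n^4|\Sigma|^4$ points of $\Sigma^n$. Over $\QQ$ we take $\Sigma=\{1,2,\ldots,|\Sigma|\}$, so all numbers that occur have polynomial bit length.

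We claim that the final point $x$ is steady. If not, some test vanishes at $x$ but does not vanish identically when the coordinates in a set $X$ vary, where $|X|\leq4$. Multiply its numerator by $\delta$ and by the numerators of all the tests that are non-zero at $x$. As a function of the coordinates in $X$, this product is a non-zero polynomial of degree less than $|\Sigma|$. It is therefore non-zero at some neighbor of $x$, and another move is possible. This proves the claim. By Theorem \ref{local-global-thm}, $\rank W(x)$ is the generic rank.

Finally, assume that the original field $K$ has at least three elements. Every minor of $W$ has degree at most two in $x_1$, because $\rank W_1\leq2$. So among any three elements of $K$, there is one whose substitution for $x_1$ preserves the generic rank. We recognize it by absorbing $x_1W_1$ into $W_0$ and running the algorithm again. We then treat $x_2,\ldots,x_n$ in the same way.
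\end{proof}

\begin{proof}[Proof of Corollary \ref{quiver-coro}]
We may assume that $\sum_v\sigma(v)\dim W(v)=0$, since otherwise no positive multiple of $\sigma$ lies in $\s_Q(W)$. Consider block matrices with $\sigma(v)$ block columns for every vertex $v$ with $\sigma(v)>0$, and $-\sigma(w)$ block rows for every vertex $w$ with $\sigma(w)<0$. Let $\mathcal A$ be the span of those matrices that have $W(p)$ in a single block, for a path $p$ between the corresponding vertices, and are zero elsewhere. By \cite[Section 2.3]{CK20}, $\sigma\in\s_Q(W)$ if and only if $\mathcal A$ contains a non-singular matrix. By \cite[Theorem 1]{CK20}, a positive multiple of $\sigma$ lies in $\s_Q(W)$ if and only if the associated operator has positive capacity. The latter means that $\mathcal A$ has full non-commutative rank \cite{GGOW20}.

There may be exponentially many paths, but few are needed. Fix $v$ and visit the vertices in topological order. At each vertex $w$, keep a set of paths from $v$ to $w$ whose matrices form a basis for the span of all such $W(p)$. For $w\neq v$, these can be chosen among the extensions by one arrow of paths kept earlier. This gives a spanning set of $\mathcal A$ of polynomial size, consisting of matrices of rank at most two. Now apply Theorem \ref{main-thm} and the non-commutative rank algorithm of \cite{IQS18}.
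\end{proof}

\section{Proof of Theorem \ref{local-global-thm}}\label{proof-sec}

We call a network \emph{active} if $b_i\neq0$ and $c_i\neq0$ for all $i$. If $\G$ is active, so is every $\G^X$. The proof of Theorem \ref{local-global-thm} requires several results on active networks.

\subsection{Small null sets}
Let $\G$ be an active network over $L$. If $\{i\}$ is null, then expanding $F^{\{i\}}$ in powers of $y_i$ gives
$$
F=0,\qquad c_ib_i=0,\qquad a_{ii}=0.
$$
In particular, $\bar c_i=\lambda_ib_i$ for a scalar $\lambda_i\neq0$.

A change of basis in the $i$th copy of $L^2$ conjugates $\G$ by a block diagonal matrix. This commutes with (\ref{flow-eqn}), fixes $F$ and all the $a_{ik}$, and multiplies $\lambda_i$ by a constant. We call a basis \emph{adapted} if $b_i=(1,0)^T$ and $c_i=(0,1)$. If $\{i\}$ and $\{k\}$ are null, we choose adapted bases and write
$$
\G_{ik}=\begin{pmatrix}p_{ik}&d_{ik}\\ a_{ik}&q_{ik}\end{pmatrix},\qquad
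P_{ik}=p_{ik}-p_{kk},\qquad R_{ik}=q_{ki}-q_{kk},\qquad m_{ik}=P_{ik}-R_{ik}.
$$
Note that
\begin{equation}\label{parallel-eqn}
a_{ik}=a_{ki}=0\ \Longrightarrow\ \G_{ik}b_k=p_{ik}b_i\ \text{ and }\ c_k\G_{ki}=q_{ki}c_i .
\end{equation}
In this case $p_{ik},q_{ki},P_{ik}$, and $R_{ik}$ do not depend on the adapted bases.

\begin{lemma}\label{pair-lemma}
Assume that $\{i,k\}$ is null.
\begin{enumerate}[(i)]
\item We have $a_{ki}=-a_{ik}$ and $a_{ik}m_{ik}=0$.
\item We have
$$
\Big(\frac{\lambda_i}{\lambda_k}\Big)^{\{k\}}=\frac{\lambda_i}{\lambda_k}\cdot\frac{1+y_kR_{ik}}{1+y_kP_{ik}} .
$$
Thus $m_{ik}$ is the logarithmic derivative of $(\lambda_k/\lambda_i)^{\{k\}}$ at $y_k=0$, and $m_{ik}=0$ if and only if this function is independent of $y_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $a_{kk}=0$, we have $\G_{kk}b_k=p_{kk}b_k$ and $c_k\G_{kk}=q_{kk}c_k$. So (\ref{flow-eqn}) gives
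$$
b_i^{\{k\}}=\frac{(1+y_kP_{ik},\ y_ka_{ik})^T}{1-y_kp_{kk}},\qquad
c_i^{\{k\}}=\frac{(y_ka_{ki},\ 1+y_kR_{ik})}{1-y_kq_{kk}} .
$$
As $\{i\}$ is null for $\G^{\{k\}}$, the product $c_i^{\{k\}}b_i^{\{k\}}$ is zero. Its numerator is
$$
y_k(a_{ki}+a_{ik})+y_k^2(a_{ki}P_{ik}+a_{ik}R_{ik}),
$$
which proves (i). The same formulas hold with $k$ in place of $i$, and $P_{kk}=R_{kk}=0$. Comparing the two cases proves (ii).
\end{proof}

\begin{remark}\label{m-rmk}
By part (ii), $m_{ik}$ does not depend on the adapted bases. Choose $u,v$ with $(b_i)_u\neq0$ and $(b_k)_v\neq0$, and let $f,g$ be as in Definition \ref{steady-defn}. Then $f/g=\lambda_k/\lambda_i$, so
$$
m_{ik}=\frac{g\,\partial_kf-f\,\partial_kg}{fg}.
$$
If $X\cup\{i,k\}$ is null, this formula also holds for $\G^X$. Hence $m_{ik}\neq0$ implies $m^X_{ik}\neq0$. If moreover $\G$ is steady and $|X|\leq4$, then $m_{ik}=0$ implies $m_{ik}^X=0$.
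\end{remark}

\begin{lemma}\label{triple-lemma}
Let $i,j,k$ be distinct indices, any two of which form a null set. Assume that $a_{ik}=0$ and $a_{ij}\neq0$.
\begin{enumerate}[(i)]
\item Let $a_{jk}=0$. If $\partial_ja_{ik}=0$, then $p_{ik}=p_{jk}$. If $\partial_ja_{ki}=0$, then $q_{ki}=q_{kj}$.
\item Let $\{i,j,k\}$ be null. If $a_{jk}=0$, then $m_{ik}=m_{jk}$. If $a_{jk}\neq0$, then $a_{ij}m_{ik}=a_{jk}m_{ki}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{derivative-eqn}),
$$
\partial_ja_{ik}=c_j\G_{ji}\G_{ik}b_k+c_i\G_{ij}\G_{jk}b_k+c_i\G_{ik}\G_{kj}b_j .
$$
In adapted bases, $c_i\G_{ij}\G_{jk}b_k=a_{ij}p_{jk}+q_{ij}a_{jk}$, and similarly for the other two terms. Using Lemma \ref{pair-lemma}(i) and $a_{ik}=0$, we obtain
\begin{align*}
\partial_ja_{ik}&=a_{ij}(p_{jk}-p_{ik})+a_{jk}(q_{ij}-q_{ik}),\\
\partial_ja_{ki}&=a_{ij}(q_{ki}-q_{kj})+a_{jk}(p_{ki}-p_{ji}).
\end{align*}
This proves (i). If $\{i,j,k\}$ is null, then $a^{\{j\}}_{ik}+a^{\{j\}}_{ki}=0$, so the two derivatives add up to zero:
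$$
a_{ij}(m_{jk}-m_{ik})+a_{jk}(m_{ki}-m_{ji})=0 .
$$
Part (ii) follows, because $m_{ji}=0$, and $m_{jk}=0$ when $a_{jk}\neq0$.
\end{proof}

\begin{lemma}\label{twin-lemma}
Let $j,k,l$ be distinct indices that form a null set. Assume that $m_{kl}\neq0$ and $m^{\{k,l\}}_{jk}=m^{\{k,l\}}_{jl}=0$. Then
$$
m_{kl}\,\G_{jk}b_k+m_{lk}\,\G_{jl}b_l=\psi\, b_j ,
$$
where the scalar $\psi=m_{kl}p_{kk}+m_{lk}p_{ll}+P_{kl}P_{lk}-R_{kl}R_{lk}$ does not depend on $j$.
\end{lemma}

\begin{proof}
Use adapted bases, and let $y$ be supported on $\{k,l\}$. We have $a_{kl}=a_{lk}=0$ by Lemma \ref{pair-lemma}(i). In view of (\ref{parallel-eqn}), the equations (\ref{system-eqn}) for $b_k(y)$ and $b_l(y)$ reduce to two scalar equations. Their solution is
$$
\Delta\, b_k(y)=(1+y_lP_{kl})\,b_k,\qquad \Delta\, b_l(y)=(1+y_kP_{lk})\,b_l,
$$
where $\Delta=(1-y_kp_{kk})(1-y_lp_{ll})-y_ky_lp_{kl}p_{lk}$. Substituting this into $b_j(y)=b_j+y_k\G_{jk}b_k(y)+y_l\G_{jl}b_l(y)$, we get
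\begin{equation}\label{bj-eqn}
\Delta\, b_j(y)=b_j+y_k\xi_k+y_l\xi_l+y_ky_l\,(P_{kl}\xi_k+P_{lk}\xi_l-P_{kl}P_{lk}b_j),
\end{equation}
with $\xi_k=\G_{jk}b_k-p_{kk}b_j$ and $\xi_l=\G_{jl}b_l-p_{ll}b_j$.

The transposed computation gives a polynomial $\Delta'$ with constant term $1$ such that
$$
\Delta' c_k(y)=(1+y_lR_{kl})\,c_k,\qquad \Delta' c_l(y)=(1+y_kR_{lk})\,c_l,
$$
and, for some columns $\xi'_k$ and $\xi'_l$,
\begin{equation}\label{cj-eqn}
\Delta'\, \bar c_j(y)=b_j+y_k\xi'_k+y_l\xi'_l+y_ky_l\,(R_{kl}\xi'_k+R_{lk}\xi'_l-R_{kl}R_{lk}b_j).
\end{equation}

The function $\lambda_k(y)\Delta'/\Delta=(1+y_lR_{kl})/(1+y_lP_{kl})$ is independent of $y_k$. So is $\lambda_j(y)/\lambda_k(y)$, by the hypothesis and Lemma \ref{pair-lemma}(ii). Hence $\lambda_j(y)\Delta'/\Delta$ is independent of $y_k$, and by symmetry also of $y_l$. It therefore equals $1$, which means that (\ref{bj-eqn}) and (\ref{cj-eqn}) coincide. Comparing coefficients gives $\xi'_k=\xi_k$, $\xi'_l=\xi_l$, and
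$$
m_{kl}\xi_k+m_{lk}\xi_l=(P_{kl}P_{lk}-R_{kl}R_{lk})\,b_j,
$$
as required.
\end{proof}

\subsection{Two criteria for a set to be null}
The first criterion says that a set of indices which is weakly attached to the others behaves like a single index.

\begin{prop}\label{replacement-prop}
Let $\G$ be an active network on $T=S\sqcup S'$, and let $i\in S$ and $h\in S'$ satisfy $a_{hi}\neq0$. Assume that $S\cup\{h\}$ and $S'\cup\{i\}$ are null, and that
$$
\rank\G_{\overline{S'}\,\overline S}\leq3,\qquad \rank\G_{\overline S\,\overline{S'}}\leq3 .
$$
Then $T$ is null.
\end{prop}

\begin{proof}
Put $H=\{0,h\}$. In adapted bases, the $3\times3$ matrices $\G_{H,\{0,i\}}$ and $\G_{\{0,i\},H}$ have determinants $a_{hi}$ and $a_{ih}=-a_{hi}$. By the rank conditions, there are unique matrices $U$ and $V$ with
$$
\G_{\overline{S'}\,\overline S}=U\,\G_{H\overline S},\qquad
\G_{\overline S\,\overline{S'}}=\G_{\overline SH}\,V .
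$$
They satisfy $e_0^TU=e_0^T$ and $Ve_0=e_0$. Consequently, row $0$ and column $0$ of the matrix $\Lambda=\G_{\overline{S'}\,\overline{S'}}-U\G_{HH}V$ are zero. For $y$ supported on $S$, formula (\ref{flow-eqn}) gives
\begin{equation}\label{port-eqn}
\G(y)_{\overline{S'}\,\overline{S'}}=\Lambda+U\,\G(y)_{HH}\,V .
\end{equation}

The map $M\mapsto\Lambda+UMV$ sends equivalent networks on $\{h\}$ to equivalent networks on $S'$, over any extension of $L$. Indeed,
$$
U(\one+\pi e_0^T)=(\one+U\pi e_0^T)\,U,\qquad (\one+e_0\rho^T)V=V(\one+e_0\rho^TV),
$$
and the new outer factors fix $\Lambda$ and have the same determinants as the old ones.

Write $b_h^S=(f,g)^T$, so that $f=1$ and $g=0$ at the origin. Put
$$
t=\frac{g}{a_{hi}f-P_{hi}\,g}\in L(y_S).
$$
This function is regular and zero at the origin. We may therefore substitute $t$ for the variable of $\G^{\{i\}}$. The result is an active network $\G'$ over $L(y_S)$ for which $S'$ is null. Its vector $b'_h$ is proportional to $(1+tP_{hi},\,ta_{hi})^T$, and hence to $b_h^S$.

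We claim that $\G'_{HH}$ and $\G^S_{HH}$ are equivalent. The set $\{h\}$ is null for both. So, after rescaling row $0$ and column $0$, they have the form
$$
\begin{pmatrix}0&c\\ b&M'\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}0&c\\ b&M''\end{pmatrix},\qquad\text{with } cb=cM'b=cM''b=0 .
$$
In an adapted basis, $M'-M''$ is upper triangular. It is thus the sum of a matrix whose columns are multiples of $b$ and a matrix whose rows are multiples of $c$. This proves the claim.

By (\ref{port-eqn}) and Lemma \ref{equiv-lemma}, $S'$ is null for $\G^S$. This means that $T$ is null for $\G$.
\end{proof}

If all pairs of indices of an active network are null, its \emph{graph} has the indices as vertices, with $i$ and $k$ adjacent when $a_{ik}\neq0$. This relation is symmetric by Lemma \ref{pair-lemma}(i). The second criterion is the one that uncovers a skew-symmetric structure.

\begin{prop}\label{skew-prop}
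Let $\G$ be an active network on $T$ for which all sets with at most four elements are null. If the graph of $\G$ is connected and $m_{ik}=0$ for all $i,k\in T$, then $T$ is null.
\end{prop}

\begin{proof}
Use adapted bases, and regard $p,d,a,q$ as $T\times T$ matrices. Adding a multiple of column $0$ to the first column of the block $k$ adds a constant to all the $p_{ik}$, $i\in T$. Adding it to the second column does the same to the $d_{ik}$. Neither operation changes the other entries or the scalars $m_{ik}$. By Lemma \ref{equiv-lemma}, we may thus assume that $p_{kk}=q_{kk}$ and $d_{kk}=0$ for all $k$. The hypothesis $m_{ik}=0$ then says that $q=p^T$. Moreover, $a$ is skew-symmetric with zero diagonal.

Write $y_ib_i(y)=(u_i,w_i)^T$. By (\ref{system-eqn}),
$$
u_i=y_i\big(1+(pu)_i+(dw)_i\big),\qquad w_i=y_i\big((au)_i+(qw)_i\big),\qquad F(y)=\sum_iw_i .
$$
Computing $\sum_iu_iw_i/y_i$ in two ways, we find that
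$$
F(y)+w^Tpu+w^Tdw=u^Tau+u^Tqw .
$$
Setting $s_{ik}=d_{ik}+d_{ki}$ and summing over unordered pairs of distinct indices, we conclude that
\begin{equation}\label{quadric-eqn}
F(y)=-w^Tdw=-\sum_{\{i,k\}}s_{ik}w_iw_k .
\end{equation}
Now $w_i=y_i\sum_ja_{ij}y_j$ up to terms of higher degree. The part of $F(y)$ of degree four is zero, since each of its monomials involves at most four variables. Hence
\begin{equation}\label{quartic-eqn}
\sum_{\{i,k\}}s_{ik}\,y_iy_k\Big(\sum_ja_{ij}y_j\Big)\Big(\sum_la_{kl}y_l\Big)=0 .
\end{equation}

We show that $s_{ik}=0$ by induction on the distance from $i$ to $k$ in the graph. If they are adjacent, the coefficient of $y_i^2y_k^2$ in (\ref{quartic-eqn}) is $s_{ik}a_{ik}a_{ki}$, so $s_{ik}=0$. Otherwise, take a shortest path from $i$ to $k$. Let $j$ be its second vertex and $l$ its next-to-last vertex, where possibly $j=l$. Every pair in $\{i,j,l,k\}$ other than $\{i,k\}$ is at smaller distance, and so contributes nothing to (\ref{quartic-eqn}). If $j\neq l$, then $a_{il}=0$. The coefficient of $y_iy_jy_ly_k$ is therefore $s_{ik}a_{ij}a_{kl}$, and again $s_{ik}=0$. It now follows from (\ref{quadric-eqn}) that $F(y)=0$.
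\end{proof}

\subsection{A smallest counterexample}
We are now ready to prove Theorem \ref{local-global-thm}.

\begin{proof}[Proof of Theorem \ref{local-global-thm}]
Let $\Theta=\Theta(x)$ be as in Definition \ref{steady-defn}(3). We will show that every zero entry of $\Theta$ remains identically zero in $\Theta(x+y)$. Since $\Theta_{I^cJ^c}=0$, the theorem then follows from (\ref{rank-eqn}).

Assume for a contradiction that there are $\alpha$, $\beta$, and $T\subseteq E$ such that $\Theta_{\alpha\beta}=0$ but $T$ is not null for $\Theta[\alpha,\beta]$. Among all such triples, choose one with $|T|$ minimal. Let $\G$ be the restriction of $\Theta[\alpha,\beta]$ to $\overline T$. Then $\G$ is a steady network on $T$, and
\begin{center}
\emph{every proper subset of $T$ is null, but $T$ is not.}
\end{center}
Since $F$ is a test, $|T|\geq5$.

The network $\G$ is active. Indeed, let $i\in T$ and $X=T\setminus\{i\}$. As $F^X=0$, we have
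$$
0\neq F(y)=y_i\,c_i^X\,(\one-y_i\G^X_{ii})^{-1}\,b_i^X .
$$
So $b_i^X\neq0$ and $c_i^X\neq0$. The entries of $b_i$ and $c_i$ are entries of $\Theta$, and $|X|<|T|$. The minimality of $|T|$ thus forces $b_i\neq0$ and $c_i\neq0$.

Let $G$ be the graph of $\G$, and let $\Nb(k)$ be the set of neighbors of a vertex $k$.

\medskip
\noindent
\textbf{Claim 1:} If $X\subseteq T$ and $|X|\leq2$, then $G-X$ is connected. In particular, $G$ is connected and every vertex has at least three neighbors.

\begin{proof}[Proof of \textbf{Claim 1}]
Assume that $G-X$ is disconnected. Each of its components is null for $\G^X$. We check the hypothesis of Lemma \ref{gluing-lemma} for $\G^X$ and two distinct components $C$ and $D$. That lemma then shows that $T$ is null for $\G$, a contradiction.

Let $k\in D$, and let $X'$ be either $X$ or $X\cup\{l\}$ with $l\in D\setminus\{k\}$. For all $i,j\in C$, steadiness gives $a_{ik}^{X'\cup\{j\}}=0$. If $i$ and $j$ are adjacent, then $a^{X'}_{ij}\neq0$, and any two of $i,j,k$ form a null set for $\G^{X'}$. So $p^{X'}_{ik}=p^{X'}_{jk}$ by Lemma \ref{triple-lemma}(i). Since $C$ is connected, (\ref{parallel-eqn}) shows that
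\begin{equation}\label{claim1-eqn}
\G^{X'}_{Ck}\,b_k^{X'}=\varphi\, b_C^{X'}
\end{equation}
for a scalar $\varphi$. This scalar is regular at the origin, because $b_C\neq0$.

For the rest of the argument, we use adapted bases for $\G^X$, drop the superscript $X$, and work modulo the line spanned by $b_C$. The case $X'=X$ of (\ref{claim1-eqn}) says that the first column of $\G_{Ck}$ is zero for every $k\in D$. Next, let $l\in D$ be adjacent to $k$, take $X'=X\cup\{l\}$, and differentiate (\ref{claim1-eqn}) at $y_l=0$. This gives
$$
\G_{Cl}\G_{lk}b_k+\G_{Ck}\G_{kl}b_l\equiv\varphi\,\G_{Cl}b_l\equiv0 .
$$
The second coordinates of $\G_{lk}b_k$ and $\G_{kl}b_l$ are $a_{lk}$ and $a_{kl}=-a_{lk}\neq0$. So $\G_{Ck}$ and $\G_{Cl}$ have congruent second columns. Since $D$ is connected, all the $\G_{Ck}$ with $k\in D$ have congruent second columns. Finally, $c_Dz$ is the sum of the second coordinates of the components $z_k$. Thus $c_Dz=0$ implies $\G_{CD}z\equiv0$, as required.
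\end{proof}

\noindent
\textbf{Claim 2:} If $m_{ik}\neq0$, then $m_{ki}\neq0$ and $\Nb(i)=\Nb(k)$.

\begin{proof}[Proof of \textbf{Claim 2}]
If $m_{ik}\neq0$, then $i\neq k$ and $i\notin\Nb(k)$. Let $D=D(i,k)$ be the component containing $i$ of the graph obtained from $G$ by deleting $k$ and $\Nb(k)$. By Lemma \ref{triple-lemma}(ii), $m_{lk}=m_{ik}\neq0$ for all $l\in D$. We first prove the following statement:
\begin{itemize}
\item[$(*)$] $|D|\leq2$, and if $|D|=2$ then the two vertices of $D$ have no common neighbor.
\end{itemize}

By Remark \ref{m-rmk} and Lemma \ref{pair-lemma}(i), for $l\in D$ we have
\begin{equation}\label{exact-eqn}
a^Z_{lk}=a^Z_{kl}=0\qquad\text{whenever } Z\cup\{l,k\}\neq T .
\end{equation}
The point is that there is no bound on the size of $Z$ here. Let $l,l'\in D$ be adjacent, and let $Z$ be a proper subset of $T\setminus\{l,l',k\}$. Then (\ref{exact-eqn}) applies to $Z\cup\{l'\}$, so Lemma \ref{triple-lemma}(i) for $\G^Z$ yields
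\begin{equation}\label{equal-eqn}
P^Z_{lk}=P^Z_{l'k},\qquad R^Z_{lk}=R^Z_{l'k}.
\end{equation}

Assume that $(*)$ fails, and put $X=T\setminus(D\cup\{k\})$. We claim that (\ref{equal-eqn}) holds with $Z=X$ for all adjacent $l,l'\in D$. If $|D|\geq3$, this has just been shown. Otherwise $D=\{l,l'\}$, and $l,l'$ have a common neighbor $j$. Since $j\notin D$, we have $j\in\Nb(k)\subseteq X$. We know (\ref{equal-eqn}) for $Z=X\setminus\{j\}$, so it suffices to show that $P^X_{lk},R^X_{lk},P^X_{l'k}$, and $R^X_{l'k}$ do not depend on $y_j$.

The set $X\cup\{k,l\}=T\setminus\{l'\}$ is null, and $a_{lj}$ and $a_{kj}$ are non-zero. So $m_{lj}^{X\cup\{k\}}=m_{kj}^{X\cup\{k\}}=0$ by Lemma \ref{pair-lemma}(i). By Lemma \ref{pair-lemma}(ii), the ratios $\lambda_l/\lambda_j$ and $\lambda_k/\lambda_j$ of $\G^{X\cup\{k\}}$ are independent of $y_j$, and hence so is $\lambda_l/\lambda_k$. Applying Lemma \ref{pair-lemma}(ii) to $\G^X$, we see that
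$$
\frac{1+y_kR^X_{lk}}{1+y_kP^X_{lk}}=1-m^X_{lk}\,y_k+m^X_{lk}P^X_{lk}\,y_k^2-\cdots
$$
is independent of $y_j$. As $m^X_{lk}\neq0$, both $P^X_{lk}$ and $R^X_{lk}$ are independent of $y_j$. The same holds for $l'$. This establishes (\ref{equal-eqn}) for $Z=X$.

Since $D$ is connected and $|D|\geq 2$, it follows from (\ref{parallel-eqn}), (\ref{exact-eqn}), and (\ref{equal-eqn}) that $\G^X_{Dk}b^X_k$ is a multiple of $b_D^X$, and that $c^X_k\G^X_{kD}$ is a multiple of $c^X_D$. The kernel of $c_k^X$ is spanned by $b_k^X$. So Lemma \ref{gluing-lemma} applies to $\G^X$ and its null sets $D$ and $\{k\}$. It shows that $T$ is null for $\G$, and this contradiction proves $(*)$.

Next, assume that $D=\{i,l\}$ with $l\neq i$. All neighbors of $i$ or $l$ outside $D$ lie in $\Nb(k)$. By Claim 1, $l$ has such a neighbor, so $m_{kl}\neq0$ by Lemma \ref{triple-lemma}(ii). By Claim 1 again, $i$ has two such neighbors $j$ and $j'$, and by $(*)$ neither of them is adjacent to $l$. But then $D(k,l)$ contains $k$, $j$, and $j'$, contradicting $(*)$ for the pair $(k,l)$.

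We conclude that $D=\{i\}$, that is, $\Nb(i)\subseteq\Nb(k)$. In particular $i$ and $k$ have a common neighbor, so $m_{ki}\neq0$ by Lemma \ref{triple-lemma}(ii). Exchanging $i$ and $k$ gives $\Nb(k)\subseteq\Nb(i)$.
\end{proof}

\noindent
\textbf{Claim 3:} $m_{ik}=0$ for all $i,k\in T$.

\begin{proof}[Proof of \textbf{Claim 3}]
By Claim 2, the relation $m_{ik}\neq0$ is symmetric, so it defines a second graph on $T$. Assume that this graph has a component $S$ with $|S|\geq2$, and put $S'=T\setminus S$. All vertices of $S$ have the same neighbors in $G$. No vertex is its own neighbor, so these neighbors lie in $S'$, and $|S'|\geq3$ by Claim 1. Fix one such neighbor $h$. The sets $S\cup\{h\}$ and $S'\cup\{i\}$, for $i\in S$, are proper subsets of $T$ and hence null. We verify the two rank conditions of Proposition \ref{replacement-prop}, which then gives the contradiction that $T$ is null.

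Let $k,l\in S$ with $m_{kl}\neq0$. For every $j\in S'$, we have $m_{jk}=m_{jl}=0$. The set $\{h,j,k,l\}$ is null, so $m_{jk}^{\{h,k,l\}}=m_{jl}^{\{h,k,l\}}=0$ by Remark \ref{m-rmk}. Thus Lemma \ref{twin-lemma} applies to $\G^{\{h\}}$. Let $z(y_h)$ be the column vector with components
$$
z_0=-\psi^{\{h\}},\qquad z_k=m^{\{h\}}_{kl}\,b^{\{h\}}_k,\qquad z_l=m^{\{h\}}_{lk}\,b^{\{h\}}_l,
$$
and all other components zero. It is regular at $y_h=0$. The lemma, together with the vanishing of $F$, $c_kb_k$, and $c_lb_l$ for $\G^{\{h\}}$, shows that
$$
\G^{\{h\}}_{\overline{S'}\bullet}\,z(y_h)=0 .
$$
Let $z$ and $z'$ be the value and the derivative of $z(y_h)$ at $y_h=0$. By (\ref{derivative-eqn}),
$$
\G_{\overline{S'}\bullet}\,z=0,\qquad \G_{\overline{S'}h}\G_{h\bullet}\,z+\G_{\overline{S'}\bullet}\,z'=0 .
$$
Since $h\in S'$, we have $\G_{h\bullet}z=0$. So both $z$ and $z'$ lie in the kernel of $\G_{\overline{S'}\bullet}$.

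In adapted bases, $z_k=(m_{kl},0)^T$, and the second coordinate of $z'_k$ is $m_{kl}a_{kh}\neq0$. Hence $z_k,z'_k$ form a basis of $K^2$. So do $z_l,z'_l$, because $m_{lk}\neq0$. It follows that $\G_{\overline{S'}k}$ and $\G_{\overline{S'}l}$ have the same column space modulo the column $\G_{\overline{S'}0}$. Since $S$ is connected by such pairs $k,l$, we get $\rank\G_{\overline{S'}\,\overline S}\leq3$.

The transposed network $\G^T$ has the same null sets and the same graph as $\G$. Transposition replaces each $\lambda_i$ by $-1/\lambda_i$, and therefore each $m^X_{ik}$ by $-m^X_{ik}$. So the same argument applies to $\G^T$, and gives $\rank\G_{\overline S\,\overline{S'}}\leq3$.
\end{proof}

By Claims 1 and 3, the network $\G$ satisfies the hypotheses of Proposition \ref{skew-prop}. Hence $T$ is null. This contradiction finishes the proof.
\end{proof}

\begin{example}
$(1)$ [\textbf{Neither saturated nor skew-symmetric}] For $\xi,\eta\in\CC^2$, consider the linear map
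$$
\CC^2\oplus\CC^2\to\CC^2\otimes\CC^2,\qquad (v,w)\mapsto\xi\otimes v-w\otimes\eta .
$$
These maps form a space of $4\times4$ matrices, familiar from the classification of spaces of low rank \cite{EH88}. It is spanned by four matrices of rank two, which we view as a representation $W$ of the $4$-Kronecker quiver. The map above kills $(\eta,\xi)$, and its generic rank is three. As this number is odd, no change of bases makes the space skew-symmetric.

Suppose that a subspace of $\CC^2\oplus\CC^2$ has projections of dimensions $r$ and $r'$ to the two summands. Then its images span a space of dimension $2r+2r'-rr'\geq r+r'$. So no subspace is shrunk, and the non-commutative rank is four. The weight $(1,-1)$ is therefore not $W$-saturated. Theorem \ref{main-thm} covers this space, while the Edmonds--Rado and skew-symmetric algorithms do not.

\medskip
\noindent
$(2)$ [\textbf{Reordering a product}] Let $<$ and $\prec$ be two total orders on $E$. Define a network by $F=0$, $b_i=(1,1)^T$, $c_i=(1,-1)$, and $\G_{ik}=\diag([k<i],[k\prec i])$, where a bracket is $1$ if its condition holds and $0$ otherwise. Then $F(y)$ is the difference of two copies of $\prod_i(1+y_i)$, multiplied out in the two orders, so $E$ is null. Two indices are adjacent exactly when the orders disagree on them, and $m_{ik}=\pm1$ for all other pairs $i\neq k$. Thus the scalars $m_{ik}$ can be non-zero in a true identity. Claims 2 and 3 exclude this only for a smallest counterexample.

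\medskip
\noindent
$(3)$ [\textbf{Principal minors}] Two $n\times n$ matrices $A$ and $A'$ have the same principal minors if and only if $A+\diag(x)$ and $A'+\diag(x)$ have the same leading principal minors. This holds if and only if, for each $k$, the leading $(k-1)\times(k-1)$ block has the same Schur complement in the leading $k\times k$ block of both matrices. The difference of these two Schur complements is itself a Schur complement, in a matrix of size $2k-1$ in which each of $x_1,\ldots,x_{k-1}$ occurs twice. So Theorem \ref{main-thm} gives another proof of the result of \cite{CGGR25} that this property can be tested in deterministic polynomial time.
\end{example}

\begin{remark}
Theorem \ref{main-thm} remains true if a fixed number $r$ of the matrices $W_1,\ldots,W_n$ have arbitrary rank. It suffices to run the algorithm at all points of a grid of size $(N+1)^r$ for the corresponding variables.

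The formalism of Section \ref{background-sec} makes sense for blocks of any size. The hypothesis on the rank is essential in Section \ref{proof-sec}, where the equation $c_ib_i=0$ determines $c_i$ from $b_i$ up to the single scalar $\lambda_i$. This suggests the following problem:
\begin{itemize}
\item[] \emph{For each fixed $r\geq3$, is there a list of tests of polynomial length for which the analogue of Theorem \ref{local-global-thm} holds when $\rank W_i\leq r$ for all $i\geq1$, with the number four replaced by a constant depending only on $r$?}
\end{itemize}
\end{remark}

\end{document}
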